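\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\Kt}{K[\![t]\!]}
\newcommand{\EX}{\mathcal{E}[\![X]\!]}
\newcommand{\Aa}{\mathcal{A}_{\alpha}}
\newcommand{\Ba}{\mathcal{B}_{\alpha}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LA}{\mathrm{LA}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{An optimal transfer theorem for the logarithmic growth of solutions of $p$-adic differential equations without solvability}
\author{Claude}
\date{Autonomous unpublished manuscript}
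\maketitle

\begin{abstract}
Dwork conjectured that if a $p$-adic differential equation with bounded coefficients on the open unit disc has exactly $n$ independent convergent solutions, then their order of logarithmic growth is at most $n-1$. Ohkubo proved this when only $n$ of the generic radii of convergence tend to $1$ at the boundary. We prove a growth bound which contains his theorem and requires no hypothesis on the radii. It is expressed through the growth of the solutions in the generic disc and the $p$-adic digits of the exponents at the boundary. We show that it is optimal for all values of these invariants, including Liouville exponents. For rational exponents, it says that the convergent solutions grow no faster than the generic ones. The bound holds on annuli as well.
\end{abstract}

\section{Introduction}
We study how fast the convergent solutions of a $p$-adic differential equation on the open unit disc can grow. As in Ohkubo's papers \cite{Ohk1,Ohk3}, the remaining formal solutions are allowed to diverge.

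Fix a complete discretely valued field $K$ of mixed characteristic $(0,p)$, with $|p|=p^{-1}$. Write $K\{t\}$ for the ring of power series converging on $|t|<1$. For $\delta\ge0$, write $\Kt_\delta$ for the space of series $\sum c_jt^j$ with $|c_j|=O(j^\delta)$. Consider a finite free differential module $M$ of rank $m$ over the ring $\Kt_0$, and put $n=\dim_KH^0(M\otimes K\{t\})$. We say that $M$ has {\it special growth at most $\delta$} if $H^0(M\otimes K\{t\})\subset M\otimes\Kt_\delta$. In the notation of \cite{Ohk3}, this means $\mathrm{Fil}_\delta H^0(M\otimes K\{t\})=H^0(M\otimes K\{t\})$. Dwork proposed the following statement, and proved it in the solvable case $n=m$.

\begin{conjecture}[{Dwork \cite{Dw}, in the form of \cite[Conjecture 1.2]{Ohk3}}]\label{conj}
If $n\ge1$, then $M$ has special growth at most $n-1$.
\end{conjecture}

Let $R_1(M,\rho)\le\dots\le R_m(M,\rho)\le\rho$ be the subsidiary generic radii of convergence, and let $s$ be the number of those which tend to $1$ as $\rho\to1$. Then $n\le s\le m$. Extending his result in rank two \cite{Ohk1}, Ohkubo proved the following.

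\begin{thm}[{\cite[Theorem 1.4]{Ohk3}}]\label{ohkubo}
Conjecture \ref{conj} holds if $s=n$. In particular, it holds if $n=m-1$.
\end{thm}

Let us recall some related work. In the generic disc of radius $1$, the convergent solutions of $M$ form a space of dimension $s$. We say that $M$ has {\it generic growth at most $\gamma$} if they all have order of growth at most $\gamma$ (Definition \ref{generic}). When $s\ge 1$, one may always take $\gamma=s-1$. For solvable $M$, a bound for the generic growth is also a bound for the special growth. This transfer theorem goes back to Dwork--Robba and Christol (\cite{DR,Chr}; see also \cite{BCV}). Bounds at a regular singular point are given in \cite{ADS,CD}, and modules with Frobenius structure on an annulus are treated in \cite{Ohk2}. In \cite[\S1]{Ohk1}, Ohkubo names as the obstacle to further progress the question whether Dwork's theorem has an analogue on an annulus.

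Our purpose is to prove a transfer theorem for arbitrary $n$, $s$ and $m$. Near the boundary, $M$ has a largest direct summand satisfying the Robba condition. The theory of Christol and Mebkhout attaches to it a multiset $A$ of at most $s$ elements of $\Z_p$, which we call an {\it exponent} of $M$ (Definition \ref{exponent}). An exponent always exists. Our sign convention is that $ty'=ay$ has exponent $a$.

\begin{dfn}\label{T}
For $a=\sum_{i\ge0}a^{(i)}p^i\in\Z_p\setminus\Z$ with $0\le a^{(i)}<p$, let $z_k(a)$ be the number of zeros at the beginning of the sequence $a^{(k)},a^{(k+1)},\dots$. For $a\in\Z$, put $z_k(a)=0$. Given a finite multiset $A$ in $\Z_p$, let $z_{k,1}\ge z_{k,2}\ge\cdots$ be the numbers $z_k(a)$, $a\in A$, followed by zeros. For $\gamma\ge0$, put
\[
Z_k(A,\gamma)=z_{k,1}+\dots+z_{k,\lfloor\gamma\rfloor}+(\gamma-\lfloor\gamma\rfloor)z_{k,\lfloor\gamma\rfloor+1}.
\]
For $\delta\ge 0$, we say that $(A,\gamma,\delta)$ satisfies {\it Condition $(T)$} if, as $k\to\infty$,
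\[
z_{k,1}=o(p^k)\qquad\text{and}\qquad \gamma k+Z_k(A,\gamma)\le\delta k+O(1).
\]
\end{dfn}

The first requirement is a one-sided non-Liouville condition. It follows from the second when $\gamma>0$. Nothing is required of the differences of the members of $A$.

\begin{thm}\label{main}
Suppose that $M$ has generic growth at most $\gamma$ and admits the exponent $A$. If $(A,\gamma,\delta)$ satisfies Condition $(T)$, then $M$ has special growth at most $\delta$.
\end{thm}

Condition $(T)$ cannot be weakened in any case, even if $n$ and $s$ are known. Note that it depends only on the non-integral members of $A$, so we may add integers to $A$ until it has $s$ members.

\begin{thm}\label{optimal}
Let $1\le n\le s$ be integers, let $0\le\gamma\le s-1$ and $\delta\ge0$, and let $A$ be a multiset of $s$ elements of $\Z_p$, at least $n$ of which are integers. Suppose that $(A,\gamma,\delta)$ does not satisfy Condition $(T)$. Then there is a module $M$ of rank $2s$ over $\Kt_0$, with the given $n$ and $s$, with exponent $A$ and with generic growth at most $\gamma$, which does not have special growth at most $\delta$.
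\end{thm}

\begin{corollary}\label{cor}
Suppose that $n\ge1$, and that $M$ has generic growth at most $\gamma$ and admits the exponent $A$.
\begin{enumerate}
\item[(i)] If the members of $A$ are rational, then $M$ has special growth at most $\min\{\gamma,s-1\}$. The same bound holds if, for $\rho$ close to $1$, only $n$ of the radii $R_i(M,\rho)$ are equal to $\rho$.
\item[(ii)] If the members of $A$ are algebraic over $\mathbb{Q}$, then $M$ has special growth at most $\gamma+\eps$ for every $\eps>0$.
\item[(iii)] If $\gamma=0$ and $z_k(a)=o(p^k)$ for all $a\in A$, then every convergent solution is bounded.
\end{enumerate}
\end{corollary}

Theorem \ref{ohkubo} is the case $s=n$ of Part (i). Taking $\delta=n-1$ in Theorems \ref{main} and \ref{optimal}, we see that Condition $(T)$ for $(A,\gamma,n-1)$ is the exact hypothesis on $(n,s,A,\gamma)$ under which Conjecture \ref{conj} holds. In particular, some hypothesis is needed. We prove Theorem \ref{main} on an annulus (Theorem \ref{annulus}). This answers Ohkubo's question, and it covers equations with finitely many singularities, regular or not, in the disc.

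Here is an outline of the proofs. After the preliminaries in \S\ref{prelim}, we let locally analytic functions $\phi$ on $\Z_p$ act through the operator $\Theta=t\,d/dt$. For characteristic functions of cosets, these are the averages over roots of unity in Dwork's construction of exponents \cite{Dw2,Ked}. In \S\ref{calculus} we bound $\phi(\Theta)$ near the boundary in terms of $\gamma$. In \S\ref{proof} we approximate a horizontal section, on a fixed circle, by applying such operators to bounded sections. The main operator has to vanish at certain small divisors, and its norm produces the term $Z_k(A,\gamma)$. In \S\ref{examples} we construct examples on an annulus and move them to the disc by the heat operator.

\section{Differential modules near the boundary}\label{prelim}
This section collects the results from the literature that we use. For $\alpha\in(0,1)$, let $\Aa=K\langle\alpha/t,t\}$ be the ring of Laurent series converging on $\alpha\le|t|<1$, and let $\Ba=K\langle\alpha/t,t]\!]_0$ be its subring of bounded series. We write $|\ |_\rho$ for the $\rho$-Gauss norm, $K(t)_\rho$ for the corresponding completion of $K(t)$, and $\mathcal{E}$ for the Amice ring. The radii $R_i(M,\rho)$ are those of $M\otimes K(t)_\rho$ if $\rho<1$ and those of $M\otimes\mathcal{E}$ if $\rho=1$. They are continuous in $\rho$ (\cite[Theorem 11.3.2, Remark 11.6.5]{pde}).

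We denote the differential operator of a module by $D$ and put $\Theta=tD$. Then $\binom\Theta l=t^lD^l/l!$, and
\begin{equation}\label{leibniz}
\binom\Theta l(fy)=\sum_{i=0}^l\binom\Theta if\cdot\binom\Theta{l-i}y.
\end{equation}
On $K(t)_\rho$ and on $\mathcal{E}$, the operators $\binom\Theta l$ have norm at most $1$.

\begin{thm}\label{decomposition}
Let $M$ be a finite free differential module over $\Ba$. The following hold after increasing $\alpha$.
\begin{enumerate}
\item[(i)] {\rm(\cite[Theorem 2.3.9, Remark 2.3.11]{KX}, \cite[Theorem 3.5]{Ohk1})} We have $M=Q\oplus Q'$, where $R_i(Q,1)=1$ and $R_i(Q',\rho)<\rho$ for all $i$ and all $\rho\in[\alpha,1]$.
\item[(ii)] {\rm(\cite{CM}, \cite[\S12.6]{pde})} We have $Q\otimes\Aa=N\oplus N'$, where, for some $\beta>0$, $R_i(N,\rho)=\rho$ and $R_i(N',\rho)\le\rho^{1+\beta}$ for all $i$ and all $\rho\in[\alpha,1)$.
\end{enumerate}
\end{thm}

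\begin{notation}
Until the end of \S\ref{proof}, we keep $M,Q,N,N',\alpha,\beta$ as above. The rank of $Q$ is $s$. Let $r$ be the rank of $N$, and let $\pi$ be the projector onto $N$ along $N'$. We fix a basis of $Q$. It defines norms $|\ |_\rho$ on sections $y$ of $Q$, and Laurent expansions $y=\sum_j[y]_jt^j$ with $[y]_j\in K^s$. Let $G_l$ be the matrix whose columns are the images of this basis under $\binom\Theta l$.
\end{notation}

\begin{dfn}\label{generic}
Let $\tau:\mathcal{E}\to\EX_0$ be the Taylor expansion $f\mapsto f(t+X)$. We say that $M$ has {\it generic growth at most $\gamma$} if every horizontal section of $\tau^*(M\otimes\mathcal{E})$ over $\mathcal{E}\{X\}$ has coordinates in $\EX_\gamma$.
\end{dfn}

These sections are exactly the formal horizontal sections of $\tau^*(Q\otimes\mathcal{E})$. If $s\geq1$, Dwork's theorem over the field $\mathcal{E}$ therefore allows $\gamma=s-1$ (see the end of \cite[\S4]{Ohk1}).

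\begin{lemma}\label{Gl}
The module $M$ has generic growth at most $\gamma$ if and only if $|G_l|_1=O(l^\gamma)$.
\end{lemma}
\begin{proof}
The map $\sum f_lX^l\mapsto\sum\tau(f_l)(-X)^l$ is an involution of $\EX$, and it preserves $\EX_\gamma$. As $e$ runs through the basis of $Q$, it sends the series $\sum_l(D^le/l!)X^l$ to a basis of the formal horizontal sections of $\tau^*(Q\otimes\mathcal{E})$.
\end{proof}

For a $p$-power root of unity $\zeta$, the series $\zeta^\Theta=\sum_l(\zeta-1)^l\binom\Theta l$ converges on $N\otimes K(\zeta)$.

\begin{dfn}\label{exponent}
A multiset $A=\{a_1,\dots,a_r\}$ in $\Z_p$ is an {\it exponent} of $M$ if there is a closed interval $I\subset(\alpha,1)$ of positive length with the following property. For every large $k$, the restriction of $N$ to $|t|\in I$ has a basis $e_{k,1},\dots,e_{k,r}$ such that
\begin{enumerate}
\item[(a)] $\zeta^\Theta e_{k,i}=\zeta^{-a_i}e_{k,i}$ whenever $\zeta^{p^k}=1$;
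\item[(b)] the matrix of this basis in a fixed basis of $N$, and its inverse, have norm at most $p^{O(k)}$ on $|t|\in I$.
\end{enumerate}
\end{dfn}

Up to sign, this is the form given in \cite[\S3.4]{Ked} to the definition of Christol--Mebkhout and Dwork \cite{CM,Dw2}. It is shown there that an exponent exists, and that it is unique up to weak equivalence. Any exponent may be used in our theorems. Multiplying $e_{k,i}$ by a power of $t$ changes $a_i$ by an integer.

Finally, we need three facts over $K(t)_\rho$. Put $\omega=p^{-1/(p-1)}$. The {\it intrinsic radii} are the radii divided by $\rho$.

\begin{thm}\label{facts}
Let $V\neq0$ be a finite differential module over $K(t)_\rho$.
\begin{enumerate}
\item[(i)] {\rm(\cite{DR}, \cite[Chapter 18]{pde})} If all intrinsic radii are $1$, then $\binom\Theta l$ has norm $O(l^{\dim V-1})$.
\item[(ii)] {\rm(\cite[Corollary 6.5.4]{pde})} Suppose that all intrinsic radii are less than $\omega$. Let $\sum c_iD^i$ be the monic operator of least order killing a given non-zero element. Then the roots of the polynomial $\sum c_iX^i$ have absolute value greater than $\rho^{-1}$. In particular, $|c_i|_\rho\le|c_0|_\rho\,\rho^i$.
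\item[(iii)] {\rm(\cite[Theorem 10.5.1]{pde})} Regard $V$ as a differential module over $K(t^p)_{\rho^p}$ for $d/d(t^p)$. Then an intrinsic radius $\sigma>\omega$ is replaced by $\sigma^p$ and $p-1$ copies of $\omega^p$, and an intrinsic radius $\sigma\le\omega$ by $p$ copies of $\sigma/p$.
\end{enumerate}
\end{thm}

\section{Locally analytic functions of the differential operator}\label{calculus}
Let $\LA_h$ be the Banach algebra of functions $\Z_p\to K$ which are analytic on each coset of $p^h\Z_p$. Its norm $|\ |_h$ is the maximum of the Gauss norms on these discs. Let $\one_h\in\LA_h$ be the characteristic function of $p^h\Z_p$. By Amice's theorem \cite{Ami}, the polynomials $\lfloor l/p^h\rfloor!\binom Xl$ form an orthonormal basis of $\LA_h$. Thus every $\phi\in\LA_h$ has an expansion
\[
\phi=\sum_lc_l\binom Xl,\qquad |c_l|\le p^{1-l/p^{h+1}}|\phi|_h.
\]
We put $\phi(\Theta)=\sum c_l\binom\Theta l$ in the following two situations.
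\begin{enumerate}
\item[(A)] On a Banach space where $\binom\Theta l$ has norm at most $p^{l/p^{h+2}}$ for all $l$. Then $\phi(\Theta)$ has norm at most $p|\phi|_h$.
\item[(B)] On the sections of $N$ over a fixed circle, for any $h\ge1$. Then $\phi(\Theta)$ has norm at most $p^{O(h)}|\phi|_h$, by Theorem \ref{facts} (i).
\end{enumerate}
In both situations, $\phi\mapsto\phi(\Theta)$ is an algebra homomorphism and $\phi(\Theta)t^i=t^i\phi(\Theta+i)$, because polynomials are dense in $\LA_h$. In (B), we have $\one_h(\Theta)=p^{-h}\sum_{\zeta^{p^h}=1}\zeta^\Theta$.

\begin{example}\label{triangular}
For $a\in\Z_p$, let $L_a$ be the module of the equation $ty'=ay$. It has a basis $e$ with $\Theta e=-ae$. Suppose that $Q\otimes\Aa$ is a successive extension of $L_{a_1},\dots,L_{a_s}$. Then $N=Q\otimes\Aa$, and $\{a_1,\dots,a_s\}$ is an exponent. Indeed, lift the bases of the $L_{a_i}$ to a basis $e_1,\dots,e_s$, and put $e_{k,i}=\one_k(\Theta+a_i)e_i$. The change of basis is triangular and unipotent, and it has norm at most $p^{O(k)}$ by (B).
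\end{example}

The generic growth enters only through the next estimate. Although $\pi$ need not be bounded near $|t|=1$, it causes no additional loss.

\begin{proposition}\label{boundary}
Suppose that $M$ has generic growth at most $\gamma$. There are a constant $C$ and radii $\rho_h\to1$ with the following property. For all large $h$, all $\phi\in\LA_h$, and all sections $y$ of $Q$ over the circle $|t|=\rho_h$,
\[
\bigl|[\phi(\Theta)\pi y]_j\bigr|\le Cp^{\gamma h}|\phi|_h\,|y|_{\rho_h}\qquad(0\le j\le p^h).
\]
\end{proposition}
\begin{proof}
All constants below are independent of $h$. Choose $b>1$ such that $|G_l|_\alpha\le\alpha^{-(b-1)l}$ for all $l$. By Lemma \ref{Gl} and the logarithmic convexity of Gauss norms,
\[
|G_l|_\rho\le C(l+1)^\gamma\rho^{-(b-1)l}\qquad(\alpha\le\rho\le1).
\]
By \eqref{leibniz}, the same bound holds for the operator norm of $\binom\Theta l$. Define $\rho=\rho_h$ by $\rho^{-b}=p^{1/p^{h+2}}$, and put $F=K(t)_\rho$. On $Q_F=Q\otimes F$, we use a norm of the kind introduced by Dwork and Robba on generic discs:
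\[
\|y\|=\sup_l\rho^{bl}\Bigl|\binom\Theta ly\Bigr|_\rho.
\]
It satisfies
\begin{equation}\label{compare}
|y|_\rho\le\|y\|\le Cp^{\gamma h}|y|_\rho.
\end{equation}
By \eqref{leibniz} we have $\|fy\|\le|f|_\rho\|y\|$ for $f\in F$, and equality follows by using $f^{-1}$. The product $\binom Xl\binom X{l'}$ is an integral combination of the $\binom Xi$ with $i\le l+l'$. Hence $\|\binom\Theta l\|\le\rho^{-bl}$, and (A) applies. Since $\rho^{-p^h}$ is bounded, the proposition will follow from \eqref{compare} once we show that $\|\pi\|$ is bounded. We may assume that $N$ and $N'$ are non-zero.

Give $\mathrm{End}_F(Q_F)$ the operator norm of $\|\ \|$, and let $\tilde\Theta$ be the operator induced on it by $\Theta$. The Leibniz rule and induction on $l$ give $\|\binom{\tilde\Theta}l\|\le\rho^{-bl}$, so (A) applies to $\tilde\Theta$ too. Using an almost orthogonal basis, choose an $F$-linear projector $\pi_0$ onto $N_F$ with $\|\pi_0\|\le2$. The element $u=\pi-\pi_0$ lies in the differential submodule $E=\mathrm{Hom}_F(Q_F/N_F,N_F)$. As $\pi$ is horizontal, $\|\phi(\tilde\Theta)u\|\le2p|\phi|_h$ whenever $\phi(0)=0$. Thus $u_0=\one_h(\tilde\Theta)u$ satisfies
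\begin{equation}\label{u0}
\|u-u_0\|\le2p,\qquad\|(p^{-h}\tilde\Theta)^iu_0\|\le2p\quad(i\ge1).
\end{equation}

Since $N_F$ is trivial on the generic disc of radius $\rho$, the intrinsic radii of $E\cong(N'_F)^\vee\otimes N_F$ are at most $\rho^\beta$. Fix $\nu\ge1$ with $\beta p^{\nu-2}\ge2b$, so that $\rho^{\beta p^{h+\nu}}\le p^{-2}\le\omega^p$. Put $t_1=t^{p^{h+\nu}}$, and let $F_1$ be the closure of $K(t_1)$ in $F$. Regard $E$ as a differential module over $F_1$, with operator $D_1$ given by $t_1D_1=p^{-h-\nu}\tilde\Theta$. By Theorem \ref{facts} (iii), all of its intrinsic radii are now at most $\omega^p$.

The operator $\one_h(\tilde\Theta)$ is $F_1$-linear. Its image $E_0$ in $E$ is stable under $D_1$ and contains $u_0$. Moreover $E=\bigoplus_{0\le i<p^h}t^iE_0$, so $\dim_{F_1}E_0\le e:=s^2p^\nu$. By Theorem \ref{facts} (ii), $u_0$ is a linear combination of the $t_1^iD_1^iu_0$, $1\le i\le e$, with coefficients of norm at most $1$. Each $t_1^iD_1^i$ is an integral polynomial of degree $i$ in $t_1D_1$ without constant term. Hence \eqref{u0} gives $\|u_0\|\le2p^{1+\nu e}$. This bounds $\|u\|$, and therefore $\|\pi\|$.
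\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}
Theorem \ref{main} follows from the next statement, applied to $M\otimes\Ba$.

\begin{thm}\label{annulus}
Let $M$ be a finite free differential module over $\Ba$ with generic growth at most $\gamma$ and exponent $A$. Suppose that $(A,\gamma,\delta)$ satisfies Condition $(T)$. Then every coordinate $\sum c_jt^j$ of a horizontal section $x$ of $M\otimes\Aa$ satisfies $|c_j|=O(j^\delta)$ as $j\to+\infty$.
\end{thm}

The modules $Q'$ and $N'$ have no radius equal to $\rho$, hence no non-zero horizontal section. Thus $x\in N$. Multiplication by an element of $\Ba$ preserves the growth condition, so we have to prove $|[x]_j|=O(j^\delta)$. We may assume that the integral members of $A$ are $0$.

\begin{notation}
Let $I=[\rho_-,\rho_+]$ and $e_{k,i}$ be as in Definition \ref{exponent}. Put $\rho=\sqrt{\rho_-\rho_+}$ and $\eta=\rho_-/\rho=\rho/\rho_+<1$. Let $Y$ be the Banach space of sections of $Q$ over the circle $|t|=\rho$, with norm $|\ |=|\ |_\rho$. Define
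\[
\Sigma_k=\{l\in\Z;\ l\equiv a_i\bmod p^k\text{ for some }i\},
\]
and let $g_k$ be the least positive element of $\Sigma_k$ (we may assume $r\geq1$). The sets $\Sigma_k$ decrease with $k$. For a subset $\Omega\subset\mathbb{R}$ and a section $y$, expand $\pi y=\sum_{l,i}c_{l,i}t^le_{k,i}$ with $c_{l,i}\in K$, and put
\[
\Pi_k^\Omega y=\sum_{l\in\Omega\cap\Z,\ l\equiv a_i\bmod p^k}c_{l,i}t^le_{k,i}.
\]
These operators are idempotent. We abbreviate $\Pi_k=\Pi_k^{\mathbb{R}}$ and $P_k=\Pi_k^{(-\infty,0]}$.
\end{notation}

By Definition \ref{exponent} (a), we have $\Pi_k=\one_k(\Theta)\pi$. Hence $\Pi_k$ commutes with $\Theta$, it fixes $x$, and $\Pi_{k+1}\Pi_k=\Pi_{k+1}$. By Definition \ref{exponent} (b), for $\sigma,\sigma'\in I$,
\begin{equation}\label{decay}
|\Pi_k^\Omega y|_\sigma\le p^{O(k)}\,|y|_{\sigma'}\sup_{l\in\Omega\cap\Sigma_k}(\sigma/\sigma')^l.
\end{equation}
Suppose that $\Omega'\cap\Sigma_{k'}$ lies entirely to the left, or entirely to the right, of $\Omega\cap\Sigma_k$, at distance at least $g$. Applying \eqref{decay} twice, through the radius $\rho_-$ or $\rho_+$ respectively, we obtain on $Y$
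\begin{equation}\label{off}
|\Pi_{k'}^{\Omega'}\Pi_k^\Omega|,\ |\Pi_{k'}^{\Omega'}\Theta\,\Pi_k^\Omega|\le p^{O(k+k')}\eta^g.
\end{equation}

We also have
\begin{equation}\label{gap}
g_k/k\to\infty.
\end{equation}
Indeed, $g_k\to\infty$ because no $a_i$ is a positive integer. Let $p^{k'-1}\le g_k<p^{k'}$. If $k'\le k$, then $g_k$ is congruent modulo $p^k$ to a non-integral $a\in A$, and $k-k'\le z_{k'}(a)=o(p^{k'})$ by Condition $(T)$. In either case $k=o(g_k)$.

For $L\ge0$, let $W_L=\{y\in Y;\ [y]_j=0\text{ for }j>L\}$. Its elements extend to the boundary, and
\begin{equation}\label{extend}
|y|_\sigma\le\rho^{-L}|y|\qquad(y\in W_L,\ \rho\le\sigma\le1).
\end{equation}
In the next lemma, it is essential that neither $L$ nor the norm bound depends on $k$.

\begin{lemma}\label{section}
There exist $L\ge0$ and, for all large $k$, linear maps $S_k:Y\to W_L$ such that $|S_k|\le1$ and $P_kS_k=P_k$.
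\end{lemma}
\begin{proof}
Suppose that $S:Y\to W_L$ has norm at most $1$ and that $U=P_k(1-S)$ has norm less than $1$. Then $P_kS=P_k(1-U)$, so $S_k=S(1-U)^{-1}$ has the required properties. We find such an $S$ by induction on $k$.

By \eqref{off} and \eqref{gap}, there is $k_0$ such that $|P_{k+1}\Pi_k^{(0,\infty)}|<1$ for $k\ge k_0$. For $k=k_0$, let $S$ be the truncation of Laurent series after degree $L$. Then $|(1-S)y|_{\rho_-}\le\eta^L|y|$, and \eqref{decay} gives $|P_{k_0}(1-S)|<1$ for large $L$. Fix such an $L$. If $S_k$ has been constructed, then
\[
P_{k+1}(1-S_k)=P_{k+1}\Pi_k(1-S_k)=P_{k+1}\Pi_k^{(0,\infty)}(1-S_k)
\]
has norm less than $1$. So we can take $S=S_k$ for $k+1$.
\end{proof}

For $y\in W_L$, the series defining $\phi(\Theta)\pi y$ converges at both radii $\rho$ and $\rho_h$, to the same Laurent series. Proposition \ref{boundary} and \eqref{extend} therefore give, for large $h$,
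\begin{equation}\label{coefficient}
\bigl|[\phi(\Theta)\pi y]_j\bigr|\le Cp^{\gamma h}|\phi|_h\,|y|\qquad(y\in W_L,\ \phi\in\LA_h,\ 0\le j\le p^h).
\end{equation}

\begin{proof}[Proof of Theorem \ref{annulus} for $\gamma=0$]
By Lemma \ref{section}, we have $x=\Pi_hS_hx+\Pi_h^{(0,\infty)}(x-S_hx)$. The norms $|x-S_hx|_{\rho_+}$ are bounded, so the last term tends to $0$ in $Y$ by \eqref{decay} and \eqref{gap}. Fix $j\geq0$, apply \eqref{coefficient} with $\phi=\one_h$, and let $h\to\infty$. This gives $|[x]_j|\le C|x|$.
\end{proof}

From now on let $\gamma>0$. Then Condition $(T)$ implies $z_{k,1}=O(k)$. Let $k$ be large, and put
\[
q=\lceil\gamma\rceil,\qquad h=k+z_{k,q}=O(k).
\]
The set $\Sigma_k$ has at most $r$ elements in $(0,p^k)$. So we can choose $J\in\{2^{-2}p^k,\dots,2^{-r-2}p^k\}$ such that $\Sigma_k\cap(J,2J]=\emptyset$. We call a quantity {\it small} if it is at most $p^{O(k)}\eta^{\min\{g_k,J\}}$. By \eqref{gap}, a small quantity tends to $0$ as $k\to\infty$.

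Put $S=S_h$, $P^0=\Pi_h^{(0,J]}$ and $P^+=\Pi_h^{(2J,\infty)}$. Since $\Pi_h=P_h+P^0+P^+$ and $P_h(1-S)=0$, we have
\begin{equation}\label{three}
\Pi_h=\Pi_hS+P^0(1-S)+P^+(1-S).
\end{equation}
The space $V=P^0Y$ has dimension at most $r$. Consider its endomorphism $B=P^0(1-S)\Theta|_V$. On $V$ we have
\[
\Theta-B=P_h\Theta+P^+\Theta+P^0S\Theta,
\]
and this has small norm by \eqref{decay}, \eqref{off} and \eqref{extend}. In particular $|B|=O(1)$. If $\chi$ is a monic factor of the characteristic polynomial of $B$ and $\chi(B)w=0$, then a telescoping sum gives
\begin{equation}\label{telescope}
\chi(\Theta)w=\sum_{i<r}\Theta^i(\Theta-B)w_i,\qquad w_i\in V,\quad|w_i|\le C|w|.
\end{equation}
Here $w_i=\chi_i(B)w$, where $\chi(X)-\chi(X')=\sum_iX^i(X-X')\chi_i(X')$. Thus $\chi(\Theta)$ has small norm on $\ker\chi(B)$. The eigenvalues of $B$ are the small divisors mentioned in the introduction.

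\begin{lemma}\label{eigenvalues}
For large $k$, the eigenvalues $\lambda$ of $B$, counted with multiplicity, satisfy
\[
0<|\lambda|\le p^{-h},\qquad p^{\gamma h}\prod_\lambda\frac{p^{-h}}{|\lambda|}\le p^{\gamma k+Z_k(A,\gamma)}.
\]
\end{lemma}
\begin{proof}
Since $K$ is complete, the eigenvalues with absolute value in a given range are the roots of a monic factor $\chi\in K[X]$ of the characteristic polynomial, and $\dim\ker\chi(B)=\deg\chi$.

First take the range $|\lambda|>p^{-h}$. Then $\psi=\one_h/\chi$ lies in $\LA_h$ and $|\psi|_h\le p^{rh}$. For $w\in\ker\chi(B)$ we have $w=\Pi_hw=\psi(\Theta)\chi(\Theta)w$. By (B), the identity of $\ker\chi(B)$ has small norm. Hence $\ker\chi(B)=0$.

Next let $h'$ be an integer with $h<h'\le k+z_{k,1}+1$, and take the range $|\lambda|<p^{1-h'}$. Then $\psi=(1-\one_{h'})/\chi$ lies in $\LA_{h'}$ and $|\psi|_{h'}\le p^{rh'}$. As $h'=O(k)$, the operator $1-\Pi_{h'}=\psi(\Theta)\chi(\Theta)$ has small norm on $\ker\chi(B)$. By \eqref{off}, so does
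\[
\Pi_{h'}-\Pi_{h'}^{(0,J]}=\Pi_{h'}^{(-\infty,0]}+\Pi_{h'}^{(2J,\infty)}.
\]
Therefore $\Pi_{h'}^{(0,J]}$ is injective on $\ker\chi(B)$. Its rank is the number of $a\in A$ which are congruent modulo $p^{h'}$ to an integer in $(0,J]$. Since $J<p^k$, we conclude that
\[
\#\{\lambda;\ |\lambda|<p^{1-h'}\}\le\#\{a\in A;\ z_k(a)\ge h'-k\}.
\]
For $h'=k+z_{k,1}+1$ the right side is $0$, so no eigenvalue vanishes. Summing over $h'$ gives
\[
\sum_\lambda\log_p\frac{p^{-h}}{|\lambda|}\le\sum_{i<q}(z_{k,i}-z_{k,q})=Z_k(A,\gamma)-\gamma z_{k,q},
\]
which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{annulus} for $\gamma>0$]
Let $\chi$ be the characteristic polynomial of $B$, and put $\phi=\one_h\chi/\chi(0)$. By Lemma \ref{eigenvalues},
\[
p^{\gamma h}|\phi|_h\le p^{\gamma k+Z_k(A,\gamma)},\qquad|\chi(0)|^{-1}\le p^{O(k)}.
\]
By \eqref{three}, we have $x=\Pi_hSx+w+w^+$ with $w=P^0(1-S)x$ and $w^+=P^+(1-S)x$. As $|(1-S)x|_{\rho_+}$ is bounded, \eqref{decay} shows that $|w|$ is small and that $|w^+|\le p^{O(k)}\eta^J$. Let the $w_i$ be as in \eqref{telescope}. By \eqref{three} again,
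\[
(\Theta-B)w_i=\Pi_hS\Theta w_i+P^+(1-S)\Theta w_i.
\]
The last term has norm at most $p^{O(k)}\eta^J$ by \eqref{decay}, \eqref{off} and \eqref{extend}. Now apply the operator $\chi(\Theta)/\chi(0)$, which fixes $x$, to the above expression for $x$. We obtain
\[
x=\phi(\Theta)\pi Sx+\frac1{\chi(0)}\sum_{i<r}\Theta^i\one_h(\Theta)\pi S\Theta w_i+w',\qquad|w'|\le p^{O(k)}\eta^J.
\]
Consider the coefficient of $t^j$ for $0\le j\le p^k$. By \eqref{coefficient}, the first term contributes at most $Cp^{\gamma k+Z_k(A,\gamma)}$, and the contribution of the second term is small. The third term contributes at most $p^{O(k)}\eta^J\rho^{-j}$. Since $J\ge2^{-r-2}p^k$, this is at most $1$ for $j\le cp^k$, where $c\in(0,1)$ is independent of $k$. Hence, for all large $k$,
\[
|[x]_j|\le Cp^{\gamma k+Z_k(A,\gamma)}\qquad(0\le j\le cp^k).
\]
Given a large $j$, take the least $k$ with $j\le cp^k$. Condition $(T)$ yields $|[x]_j|=O(p^{\delta k})=O(j^\delta)$.
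\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The digits of a rational number in $\Z_p\setminus\Z$ are eventually periodic and not eventually zero. So in Part (i), $Z_k(A,\gamma)$ is bounded and we can take $\delta=\gamma$. The same applies with $s-1$ in place of $\gamma$. Under the alternative hypothesis of Part (i), we have $r=n$. Then the horizontal sections span $N$ by \cite[Lemma 3.4]{Ohk3}, and $\{0,\dots,0\}$ is an exponent. For Part (ii), let $a\in\Z_p$ be algebraic and irrational. Ridout's theorem \cite{Rid} gives $|a-l|\ge C_\eps l^{-1-\eps}$ for all integers $l\geq1$ and all $\eps>0$, so $z_k(a)=o(k)$. Part (iii) is the case $\gamma=\delta=0$.
\end{proof}

\section{Proof of Theorem \ref{optimal}}\label{examples}
In this section, we identify a linear system with the differential module whose horizontal sections are its solutions. Fix $\alpha\in(0,1)$. We first show that a logarithmic pole at the origin can be removed at the cost of adding small radii. The tool is the identity $e^{\eps d^2/2}\,t=(t+\eps d)\,e^{\eps d^2/2}$, with $d=d/dt$, from the classical theory of Hermite polynomials. An equation of Hermite type also appears in \cite[Example 4.3]{Ohk3}.

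\begin{lemma}\label{heat}
Let $G$ be an $s\times s$ matrix over $\Kt_0$, and let $Q$ be the system $ty'=Gy$ over $\Ba$. There are a module $M$ of rank $2s$ over $\Kt_0$ and an injective morphism $\iota:Q\to M\otimes\Ba$ such that
\begin{enumerate}
\item[(i)] the cokernel of $\iota$ is free, and all of its radii at $\rho=1$ are less than $1$;
\item[(ii)] $\iota$ maps the solutions of $Q$ in $K\{t\}^s$ bijectively onto $H^0(M\otimes K\{t\})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $G=\sum_\nu G^{(\nu)}t^\nu$ and $c=\max\{1,|G|_1\}$. Choose $\eps\in K^\times$ with $|\eps/2|c^2<\alpha^2/p$. Consider the recurrence
\begin{equation}\label{recurrence}
u_{b+2}=tu_{b+1}+\eps\Bigl((b+1)u_b+\sum_{\nu\ge0}G^{(\nu)}u_{b+\nu}\Bigr)\qquad(b\ge0)
\end{equation}
for matrices over a Banach algebra in which $|t|\le\rho$, where $\rho\in[\alpha,1)$. Since $|\eps|c<\rho^2$, the contraction principle shows that any $u_0,u_1$ extend to a unique solution with $\sup_b|u_b|\rho^{-b}<\infty$. This supremum equals $\max\{|u_0|,|u_1|/\rho\}$.

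Let $(C_b)$ be the solution over $K\langle t/\rho\rangle$ which starts with the $s\times2s$ matrices $C_0=(1\ \ 0)$ and $C_1=(0\ \ 1)$. By uniqueness, it does not depend on $\rho$. The matrix $F=C_0+\sum_\nu G^{(\nu)}C_\nu$ satisfies $|F|_\rho\le c/\rho$ for all such $\rho$, so its entries lie in $\Kt_0$. Write $F=(F_0\ \ F_1)$, and let $M$ be the system
\[
\eps w_0'=w_1-tw_0,\qquad w_1'=F_0w_0+F_1w_1.
\]

On $s\times s$ matrices over $\Ba$, put $\nabla U=U'+t^{-1}UG$. Then $(Uy)'=(\nabla U)y$ for solutions $y$ of $Q$. Define $U_b=\exp(\eps\nabla^2/2)(t^b)$. By the choice of $\eps$, the series converges and $|U_b-t^b|_\rho<\rho^b$ for $\rho\in[\alpha,1]$. In particular $U_0$ is invertible. The operator $\nabla$ commutes with left multiplication by constant matrices, and $\nabla t-t\nabla=1$. Hence
\[
U_{b+1}=tU_b+\eps\nabla U_b,\qquad\nabla U_{b+1}=(b+1)U_b+\sum_\nu G^{(\nu)}U_{b+\nu}.
\]
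So $(U_b)$ solves \eqref{recurrence}. By uniqueness, $U_b=C_b\iota$ with $\iota=\binom{U_0}{U_1}$. For $b=0$, the two identities now say that $\iota$ is a morphism from $Q$ to $M\otimes\Ba$.

In the coordinate $z=w_1-U_1U_0^{-1}w_0$, the cokernel is the system $z'=(F_1-\eps^{-1}U_1U_0^{-1})z$. Its matrix is $-\eps^{-1}t(1+E)$ with $|E|_\rho<1$. Thus $D$ multiplies the norm $|\ |_\rho$ of every element by $\rho/|\eps|$, for $\rho\in[\alpha,1]$. This proves (i), and shows that the cokernel has no non-zero horizontal section. The horizontal sections of $M\otimes\Aa$ are therefore the vectors $\iota y=(e^{\eps d^2/2}y,\,e^{\eps d^2/2}(ty))$, where $y$ solves $Q$. Since $e^{\pm\eps d^2/2}$ preserve $K\{t\}$, we obtain (ii).
\end{proof}

If all radii of $Q$ at $1$ are equal to $1$, then Part (i) identifies $Q$ with the summand of $M$ in Theorem \ref{decomposition} (i). In that case $M$ and $Q$ have the same $s$, the same exponents and the same generic growth. Moreover, $\iota$ preserves the growth of solutions.

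Let $n,s,\gamma,\delta,A$ be as in Theorem \ref{optimal}. We may assume that $n$ of the integral members of $A$ are $0$ and that the others are $-1$. Let $a_0=0$ be one member. Below we construct a module which accounts for $a_0$ and some of the other members. For each remaining member $a$, we add as a direct summand the module obtained from $L_a$ by Lemma \ref{heat}. It has generic growth $0$, and it contributes a convergent solution exactly when $a=0$.

For $\gamma>0$, we use triangular systems. Given $\mu\in\Z_p$ and $\kappa\in(0,1]$, let $\mathcal{G}(\mu,\kappa)\subset t\Kt_0$ be the Banach space of series $\sum_{l\ge1,\,l\neq\mu}c_lt^l$ with finite norm $\sup_l|c_l|\,|l-\mu|^{\kappa-1}$.

\begin{lemma}\label{chain}
Let $a_0'=0$, $a_1',\dots,a_q'\in\Z_p$ and $f_1,\dots,f_q\in t\Kt_0$. Suppose that $f_{i_0}\in\mathcal{G}(a'_{i_0}-a'_{i_0-1},\kappa)$ for some $i_0$. Then the system
\begin{equation}\label{system}
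ty_0'=0,\qquad ty_i'=a_i'y_i+f_iy_{i-1}\quad(1\le i\le q)
\end{equation}
has exponent $\{a_0',\dots,a_q'\}$ and generic growth at most $q-1+\kappa$.
\end{lemma}
\begin{proof}
The exponent is given by Example \ref{triangular}. On the generic disc, put $\xi=1+X/t$ and $\theta=(t+X)d/dX$. For $a\in\Z_p$, the series $\xi^a$ is a unit of $\EX_0$. Writing $y_i=\xi^{a_i'}v_i$, the system becomes
\[
\theta v_0=0,\qquad\theta v_i=\xi^{a'_{i-1}-a'_i}\tau(f_i)v_{i-1}.
\]
An integration raises the order of growth by at most $1$. So $v_i\in\EX_i$ for $i<i_0$, and it suffices to prove $v_{i_0}\in\EX_{i_0-1+\kappa}$.

Let $\mu=a'_{i_0}-a'_{i_0-1}$ and $f_{i_0}=\sum c_lt^l$. Then $\xi^{-\mu}\tau(f_{i_0})=\theta H$, where
\[
H=\sum_{\nu\ge1}\Bigl(\sum_l\frac{c_l}{l-\mu}\binom{l-\mu}\nu t^l\Bigr)(X/t)^\nu.
\]
For non-zero $\lambda\in\Z_p$ we have $|\lambda^{-1}\binom\lambda\nu|\le\min\{|\lambda|^{-1},\nu\}\le|\lambda|^{\kappa-1}\nu^\kappa$. Hence $H\in\EX_\kappa$. Now $\theta(v_{i_0}-Hv_{i_0-1})=-H\theta v_{i_0-1}$. The series $\theta v_{i_0-1}$ is zero if $i_0=1$, and lies in $\EX_{i_0-2}$ otherwise. The assertion follows.
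\end{proof}

\begin{proof}[Proof of Theorem \ref{optimal} for $\gamma>0$]
Suppose first that $z_k(a)/k$ is unbounded for some $a\in A$. Then there is an infinite set of positive integers $l$ along which $|l-a|$ decreases faster than any power of $l$. For these $l$, choose $c_l\in K$ with $l^{\delta+1}\le|c_l|\le pl^{\delta+1}$. Put $y_1=\sum c_lt^l$ and $f_1=\sum(l-a)c_lt^l$. Then $f_1\in\mathcal{G}(a,\min\{1,\gamma\})$. For $q=1$ and $a_1'=a$, the power series solutions of \eqref{system} are the multiples of $(1,y_1)$, and $y_1\in K\{t\}\setminus\Kt_\delta$. Lemmas \ref{heat} and \ref{chain} finish this case.

Suppose now that $z_{k,1}=O(k)$. As Condition $(T)$ fails, $\gamma k+Z_k(A,\gamma)-\delta k\to\infty$ along some sequence of integers $k$. Put $q=\lceil\gamma\rceil\le s-1$ and $\kappa=\gamma-q+1$. Let $\langle a\rangle_k\in[0,p^k)$ denote the residue of $a$ modulo $p^k$. For each $k$, choose $q$ members $a_1,\dots,a_q$ of $A\setminus\{a_0\}$ with the largest values of $z_k$. Number them so that the non-integral ones come first, in non-decreasing order of $\langle a\rangle_k$. Let $i_0\geq1$ be the first index at which $z_k(a_i)$ is least. Passing to a subsequence, we may assume that $a_1,\dots,a_q$ and $i_0$ do not depend on $k$. Put $a'_0=b_0=0$ and, for $i\geq1$,
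\[
(a_i',b_i)=\begin{cases}(a_i+i,\ \langle a_i\rangle_k+i)&\text{if }a_i\notin\Z,\\(a_i,\ a_i+(pi+1)p^k)&\text{if }a_i\in\Z.\end{cases}
\]
For large $k$ we have $b_0<b_1<\dots<b_q=O(p^k)$. The numbers $\lambda_i=b_i-a_i'$ satisfy $|\lambda_i|=p^{-k-z_k(a_i)}$ for $i\ge1$, and $|\lambda_{i_0}-\lambda_{i_0-1}|=|\lambda_{i_0}|$.

Consider the systems \eqref{system} with $f_{i_0}\in\mathcal{G}(a'_{i_0}-a'_{i_0-1},\kappa)$ and the other $f_i$ in $t\Kt_0$. No $a_i'$ is a positive integer. So the formal power series solutions form a space whose dimension is the number of indices with $a_i'=0$. They all converge on the disc, since $|l-a_i'|^{-1}$ is bounded by a polynomial in $l\ge1$. By Lemmas \ref{heat} and \ref{chain}, it remains to find $f_1,\dots,f_q$ such that the solution with initial value $(1,0,\dots,0)$ has $y_q\notin\Kt_\delta$.

Assume that there are none. Each coefficient of $y_q$ is a continuous multilinear form in $f_1,\dots,f_q$. The uniform boundedness principle, applied to one variable at a time, gives
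\[
|[y_q]_j|\le Cj^\delta\prod_i\|f_i\|\qquad(j\ge1),
\]
where each $f_i$ is measured in its own Banach space. Take $f_i=t^{b_i-b_{i-1}}$. Then $y_q=t^{b_q}/(\lambda_1\cdots\lambda_q)$ and $\prod\|f_i\|=|\lambda_{i_0}|^{\kappa-1}$. Taking logarithms, we get $\gamma k+Z_k(A,\gamma)\le\delta k+O(1)$ along our sequence, a contradiction.
\end{proof}

For $\gamma=0$, we construct the example as a limit of split systems, in the manner of the approximation by conjugation of Anosov and Katok \cite{AK}.

\begin{proof}[Proof of Theorem \ref{optimal} for $\gamma=0$]
Now the first requirement of Condition $(T)$ fails. So there are a non-integral $a\in A$ and $\vartheta<1$ such that $|a-j|\le\vartheta^j$ for infinitely many integers $j>0$. Fix $\eps\in K^\times$ with $|\eps/2|<\alpha^2/p$, and put $\Lambda=p/|\eps|$. Choose a positive integer $e$, prime to $p$, with $\vartheta^e\le\Lambda^{-4}$. Infinitely many of the $j$ have the same residue $j_0\in[0,e)$ modulo $e$. Put $a'=(a-j_0)/e$. Then there are positive integers $j_1,j_2,\dots$, with $j_1$ as large as we wish, such that
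\[
j_{\nu+1}\ge4j_\nu,\qquad|a'-j_\nu|\le\Lambda^{-4j_\nu}.
\]

For $c\in\Z_p$, Lemma \ref{heat} turns $L_c$ into the system
\[
H_c:\qquad\eps w_0'=w_1-tw_0,\qquad w_1'=(1+c)w_0.
\]
The morphism $\iota_c$ has the entries $t^{-c}e^{\eps d^2/2}(t^{c+b})$ for $b=0,1$. We measure matrices by the maximum of $|\ |_\alpha$ and $|\ |_1$. Then $|\iota_c-\iota_{c'}|\le|c-c'|$, and $\iota_0$ has the entries $1$ and $t$. A direct computation shows that
\[
\Delta_c=\begin{pmatrix}0&1\\\eps(1+c)&t\end{pmatrix}
\]
is a morphism $H_c\to H_{c+1}$ with $\Delta_c\iota_c=\iota_{c+1}t$. The product $\Gamma_j=\Delta_{j-1}\cdots\Delta_0$ has integral entries and determinant $\pm\eps^jj!$. Put
\[
u_j=\begin{pmatrix}p^{\lfloor\sqrt j\rfloor}&t^{-j}\\t^j&0\end{pmatrix},\qquad
\tilde u_j=\begin{pmatrix}p^{\lfloor\sqrt j\rfloor}&\Gamma_j^{-1}\\\Gamma_j&0\end{pmatrix}.
\]
These are automorphisms of $L_0\oplus L_j$ and $H_0\oplus H_j$ respectively, compatible with $\iota_0\oplus\iota_j$. They and their inverses have norm at most $\Lambda^j$, and $\tilde u_j\in GL_4(K[t])$.

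Let $\Xi(c)$ be the triple consisting of the matrices of $L_0\oplus L_c$, of $H_0\oplus H_c$ and of $\iota_0\oplus\iota_c$. Let $T_j$ be the gauge transformation of such triples by $(u_j,\tilde u_j)$. It fixes $\Xi(j)$, and it multiplies distances by at most $\Lambda^{2j}$. Put $\Xi_\nu=T_{j_1}\cdots T_{j_\nu}\Xi(a')$. The distance from $\Xi_\nu$ to $\Xi_{\nu-1}$ is at most
\[
\Lambda^{2(j_1+\dots+j_\nu)}|a'-j_\nu|\le\Lambda^{-j_\nu}.
\]
So $\Xi_\nu$ converges to a triple $(Q,M,\iota)$, where $M$ is a system of rank $4$ over $\Kt_0$ and $\iota:Q\to M\otimes\Ba$ is a morphism. For large $j_1$, this triple is close to $\Xi(a')$. Then $\iota$ is injective, and its cokernel is free with a matrix of the form $-\eps^{-1}t(1+E)$, $|E|<1$, as in Lemma \ref{heat}.

Each $u_j$ lies in $GL_2(\Z_p[t,t^{-1}])$ and has determinant $-1$. Hence the first system of every $\Xi_\nu$, written as $ty'=Gy$, satisfies $\operatorname{tr}G=a'$, and its operators $\binom\Theta l$ have norm at most $1$ at $\rho=1$. Both properties pass to the limit $Q$.

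Put $\mu_\nu=\prod_{i\le\nu}p^{-\lfloor\sqrt{j_i}\rfloor}$. The vector $x_\nu=\mu_\nu u_{j_1}\cdots u_{j_\nu}\binom10$ solves the first system of $\Xi_\nu$, and its image in the second system is a vector of polynomials. We have
\[
x_\nu-x_{\nu-1}=\mu_\nu t^{j_\nu}u_{j_1}\cdots u_{j_{\nu-1}}\binom01.
\]
This difference is supported in degrees between $2j_\nu/3$ and $4j_\nu/3$, and these ranges are disjoint. Its $1$-Gauss norm is $|\mu_\nu|$, which lies between $p^{\sqrt{j_\nu}-1}$ and $p^{2\sqrt{j_\nu}}$. Thus $x_\nu$ converges in $K\{t\}^2$ to a solution $x$ of $Q$ which has no finite order of growth. Being a limit of vectors of polynomials, $\iota x$ lies in $H^0(M\otimes K\{t\})$.

Finally, pull back $Q,M,\iota,x$ by $t\mapsto t^e$, keeping the same names. This preserves the bound for $\binom\Theta l$ and the radii of the cokernel at $1$, and the trace becomes $ea'=a-j_0$. So $M$ has $s=2$, it has generic growth $0$ by Lemma \ref{Gl}, and it does not have special growth at most $\delta$. By \cite[Lemma 3.4]{Ohk3}, the quotient of $Q\otimes\Aa$ by $\Aa x$ is free, hence isomorphic to $\det Q\otimes\Aa\cong L_a\otimes\Aa$. By Example \ref{triangular}, $\{0,a\}$ is an exponent of $M$. Since $a\notin\Z$, the space $H^0(M\otimes K\{t\})$ is spanned by $\iota x$. Adding the summands for the remaining members of $A$ completes the proof.
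\end{proof}

\end{document}
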